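\documentclass[aps,pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\ach}{\operatorname{arcosh}_+}
\begin{document}

\title{A Note on the Logarithm in the Viscous Range of Forced Burgers Turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
E and Vanden Eijnden [chao-dyn/9901029] argued that the velocity gradient
probability density in forced Burgers turbulence decays faster than
$|\xi|^{-3}$ until it is masked by a viscous range, usually taken to be
$\nu|\xi|^{-1}$. For smooth, periodic, white-in-time forcing we prove that the
stationary density, averaged over an octave, is of exact order
$|\xi|^{-7/2}+\nu|\xi|^{-1}\log(1/\nu|\xi|)$ throughout $1\ll-\xi\ll1/\nu$.
Thus the viscous range is not a pure power law, and it begins at
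$|\xi|\asymp(\nu\log(1/\nu))^{-2/5}$. The logarithm appears because the mean
sum of the inverse shock amplitudes grows linearly with time.
\end{abstract}

\maketitle

This note determines, up to constant factors, the left tail of the velocity
gradient probability density function (PDF) in forced Burgers turbulence at
small but finite viscosity. It sharpens the main result of E and Vanden Eijnden
\cite{note}, and shows that the accepted form of the viscous range has to be
corrected at steady state.

Let $u$ be $2\pi$-periodic with zero mean, and let
\begin{equation}\label{burgers}
u_t+uu_x=\nu u_{xx}+W_{xt},\qquad
W=\sum_{m\ge1}f_m\bigl(\beta_m(t)\cos mx+\beta_m'(t)\sin mx\bigr).
\end{equation}
Here $\beta_m,\beta'_m$ are independent Brownian motions, $f_m$ decays faster
than any power of $m$, and $f_1f_2\ne0$. We write $c$ and $C$ for small and
large positive constants that depend only on the force, and $X\asymp Y$ for
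$cY\le X\le CY$. The viscosity is always assumed small enough. For $\xi<0$, the
stationary PDF of $u_x$ averaged over an octave is
\[
\bar Q^\nu(\xi)=|\xi|^{-1}\,\Pb(2\xi\le u_x<\xi).
\]
Our main result is that, \emph{uniformly in $\nu$,}
\begin{equation}\label{main}
\bar Q^\nu(\xi)\asymp|\xi|^{-7/2}+\frac{\nu}{|\xi|}\log\frac1{\nu|\xi|}
\qquad\text{for}\quad C\le-\xi\le c/\nu .
\end{equation}
In particular the first range is masked by the second at
\begin{equation}\label{cross}
|\xi_M|\asymp\bigl(\nu\log(1/\nu)\bigr)^{-2/5}.
\end{equation}

The conclusion of \cite{note}, written in answer to Kraichnan \cite{kra}, is that
the first range has an exponent $\alpha>3$ and that $\xi_M=o(\nu^{-1/2})$. It
rests on matched asymptotics. The value $\alpha=7/2$ was predicted by E, Khanin,
Mazel and Sinai \cite{ekms97}, derived from master equations in \cite{eve}, and
observed numerically by Bec \cite{bec}; see \cite{bk} for a review. The range
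$\nu|\xi|^{-1}$ is due to Gotoh and Kraichnan \cite{gk}. It is recovered in
\cite{note} under the assumption that the shock amplitude has a finite inverse
moment, and it leads to the estimate $\nu^{-2/5}$ for the crossover \cite{bfk}.
According to (\ref{main}) and (\ref{cross}), both miss a logarithm for the
steady state of (\ref{burgers}). For instance, at $|\xi|=\nu^{-1/2}$ the
quantity $|\xi|^3\bar Q^\nu$ diverges as $\nu\to0$, whereas Eq.~(27) of
\cite{note} gives a finite limit. The closest rigorous work is that of
Boritchev \cite{bor}, who found the order of the moments of $u_x$ of order at
least one. Those moments do not determine either range.

To prove (\ref{main}) we work with the solution started from rest at time $-T$,
where $T\ge2$ is an integer. Let $\xi^\nu_T$ be its gradient at $x=t=0$, and let
$p^\nu_T(R)=\Pb(\xi^\nu_T<-R)$. We drop the superscript when $\nu=0$, and
$T=\infty$ denotes the steady state. In the inviscid solution, let $n_T(ds)$ be
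the mean number of shocks per unit length with amplitude $s=u_--u_+>0$ in $ds$.
Define
\[
D_T(s_0)=\int_{s>s_0}\frac{n_T(ds)}s,\qquad
I_T(r)=\int\frac8s\,\ach\Bigl(\frac s{\sqrt{8r}}\Bigr)\,n_T(ds),
\]
where $\ach z=\operatorname{arcosh}\max(z,1)$. Thus $D_T(0)$ is the quantity
$\rho\langle|s|^{-1}\rangle$ of \cite{note}. Four statements are proved in the
appendices.

\emph{First, the viscous tail is the sum of the inviscid tail and a shock layer
term. For $T\le\log^2(1/\nu)$ and $R\ge1$,}
\begin{equation}\label{split}
p_T(R+\nu^cR)-\mathcal E\le p^\nu_T(R)-\nu I_T(\nu R)\le p_T(R-\nu^cR)+\mathcal E,
\qquad \mathcal E=\nu^c(\nu+R^{-5/2}).
\end{equation}
Minus the derivative of $\nu I_T(\nu R)$ in $R$ is the expression of Gotoh and
Kraichnan, Eq.~(A15) of \cite{note}, whose justification was left open there.

\emph{Second, the inverse moment grows linearly with time:}
\begin{equation}\label{D}
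D_T(0)\le CT,\qquad
D_T(s_0)\ge c\min\bigl(T,\log(1/s_0)\bigr)\quad\text{for } T\ge C,\ s_0\le c.
\end{equation}

\emph{Third, the inviscid tail obeys the $7/2$ law uniformly in time:}
\begin{equation}\label{inv}
p_T(R)\le CR^{-5/2},\qquad
p_T(\tfrac54R)-p_T(\tfrac74R)\ge cR^{-5/2}\quad\text{for } R,T\ge C .
\end{equation}

\emph{Fourth, the remote past is forgotten at a rate independent of $\nu$:}
\begin{equation}\label{mix}
\E|\xi^\nu_T-\xi^\nu_{T'}|\le C\nu^{-1}e^{-cT}\qquad\text{for } T\le T'\le\infty .
\end{equation}

We now deduce (\ref{main}). The difference $\ach z-\ach(z/\sqrt2)$ is bounded,
and is at least $\log\sqrt2$ when $z\ge\sqrt2$. Hence
\begin{equation}\label{octave}
cD_T(4\sqrt r)\le I_T(r)-I_T(2r)\le CD_T(0).
\end{equation}
Also, by (\ref{D}), changing $r$ by a factor $1+\lambda$ with $|\lambda|\le1/2$
changes $I_T(r)$ by at most $CT|\lambda|^{1/2}$.

The upper bound in (\ref{octave}) grows with $T$, but $I_T(r)$ stops changing
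once $T\ge T_1=\lceil C\log(1/r)\rceil$. To see this, let $r\le1/2$ and
$T\ge T_1$, and introduce the auxiliary viscosity $\mu=e^{-\kappa T}$, with
$\kappa$ a small constant. Then $R=r/\mu\ge\mu^{-1/2}$. By (\ref{mix}),
$p^\mu_{T+1}(R)$ lies between $p^\mu_T(R\pm1)\mp\mu^2$. Applying (\ref{split})
and (\ref{inv}) to these three probabilities and dividing by $\mu$, we get
$|I_{T+1}(r)-I_T(r)|\le CT\mu^c$. This is summable in $T$, so
$I_T(r)=I_{T_1}(r)+O(1)$. Together with (\ref{D}) and (\ref{octave}), this gives
\begin{equation}\label{log}
I_T(r)-I_T(2r)\asymp\log(1/r)\qquad\text{for } r\le c,\ T\ge T_1 .
\end{equation}
Finally let $R=|\xi|$, $r=\nu R$ and $T=\lfloor\log^2(1/\nu)\rfloor\ge T_1$. By
(\ref{mix}), $p^\nu_\infty(R)$ lies between $p^\nu_T(R\pm\nu)\mp\nu^2$, and
likewise at $2R$. Therefore (\ref{split}), (\ref{inv}) and (\ref{log}) give
\[
p^\nu_\infty(R)-p^\nu_\infty(2R)\asymp R^{-5/2}+\nu\log(1/\nu R),
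\]
which is (\ref{main}).

The logarithm has a simple interpretation. A shock is a point with two minimizing
characteristics. If they were far apart $k$ time units ago and have approached
each other since, the shock is exponentially weak in $k$. Such shocks are rare,
but their layers, of width $\nu/s$, are wide. Each unit of the past contributes a
comparable fraction of space, until $s^2/\nu$ falls below $|\xi|$. The
correspondence between shock layers and nearly degenerate minima is familiar from
the droplet theory of directed polymers \cite{hf,ld}, and it guides the proofs.

In conclusion, the pure $-1$ range belongs to transient states. At fixed $T$ it
follows from (\ref{split}), since $I_T(r)-I_T(2r)\to4D_T(0)\log2$ as $r\to0$.
This is the constant given in \cite{note}, and by (\ref{D}) it has no steady
state limit. We do not obtain pointwise bounds on the PDF, nor the values of the
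constants in (\ref{main}).

\appendix

\section{The force seen from a minimizer}\label{A}

Unless stated otherwise, $t\in[0,T]$ now runs backward from the instant of
observation, and $W(x,t)$ is the potential accumulated over the last $t$ time
units. We call $[k,k+1]$ window $k$. We write $\chi_k$ for its indicator, and
$\int_k$, $\sup_k$ for integrals and suprema over it. For a path $y$ put
$\|y\|^2=\int_0^T\dot y^2dt$. Integrals against the noise are defined by parts:
$\int\Gamma(y,dt)=[\Gamma(y(t),t)]-\int\Gamma_y\,\dot y\,dt$.

We recall the variational formula \cite{ekms00}. The inviscid solution is
$u=\psi_T'$, where
\[
\psi_T(x)=\min_{\gamma(0)=x}A(\gamma),\qquad
A(\gamma)=\tfrac12\|\gamma\|^2+\int_0^TW(\gamma,dt).
\]
Minimizers are characteristics, that is, $d\dot\gamma=W_x(\gamma,dt)$ and
$\dot\gamma(T)=0$. Shocks are the points with more than one minimizer, and
elsewhere $u=-\dot\gamma(0)$. For a characteristic $\gamma$ define
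\[
G(y,t)=\int_0^t\bigl[W(\gamma+y,dt')-W(\gamma,dt')-yW_x(\gamma,dt')\bigr].
\]
For paths with $y(0)=0$,
\[
A(\gamma+y)-A(\gamma)=H(y):=\tfrac12\|y\|^2+\int_0^TG(y,dt).
\]
So $\gamma$ is a minimizer exactly when $G$ lies in the convex set
$\cC=\{G:H\ge0\}$. Under $\E$, the field $G$ is always that of the minimizer from
$x=0$.

\emph{Local bounds.} Let
$N_k=2+\sup_k\|G_{yy}(\cdot,t)-G_{yy}(\cdot,k)\|_{C^4}$. Let $N'_k$ be one plus
the largest $C^8$ norm of an increment of $W$ in window $k$. Compare a minimizer
with the path that crosses this window linearly, at speed at most $\pi$, and
afterwards differs from it by a multiple of $2\pi$. This gives
$\int_k\dot\gamma^2\le CN_k'^2$. Hence $N_k\le CN_k'^2$, and
$\E e^{cN_k}\le C$.

Taylor's formula gives $H=\frac12q+(\text{cubic form})+\mathcal R$, where
\begin{equation}\label{taylor}
q(y)=\|y\|^2+\int y^2G_{yy}(0,dt),\qquad
|\mathcal R(y)|\le C\sum_kN_k\sup\nolimits_k|y|^3
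\Bigl(\sup\nolimits_k|y|+\int_k|\dot y|\Bigr).
\end{equation}
We shall use the functions
\[
g_2=1-\cos y,\qquad g_3=g_2\sin y,\qquad g_4=g_2^2,\qquad
w_k(y)^2=\int_kg_2(y)\,dt .
\]
Let $y$ solve $d\dot y=G_y(y,dt)$, and in window $k$ put
\[
\rho=\operatorname{dist}(y,2\pi\mathbb Z)+|\dot y-G_y(y,t)+G_y(y,k)|/N_k,
\qquad\rho_k=\sup\nolimits_k\rho .
\]
Then
\begin{equation}\label{ode}
|\dot y|\le N_k\rho,\qquad|\dot\rho|\le2N_k\rho,\qquad
w_k^2\ge c\min(1,\rho_k)^2/N_k .
\end{equation}
The first two bounds follow from the equation. For the third, $\rho$ stays
comparable with $\rho_k$ for a time $c/N_k$, and $|\dot y|\ge N_k\rho/2$ whenever
$\operatorname{dist}(y,2\pi\mathbb Z)\le\rho/4$. So $y$ spends a fixed fraction
of that time at distance at least $c\min(1,\rho_k)$ from $2\pi\mathbb Z$.

A Jacobi field is a solution of $d\dot J=JG_{yy}(0,dt)$. With
$v_k^2=\int_kJ^2$, the same argument gives
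\begin{equation}\label{jac}
\sup\nolimits_k\bigl(|J|+|\dot J|/N_k\bigr)\le
C\min\Bigl(\sqrt{N_k}\,v_k,\ N_k\int_k|J|\Bigr).
\end{equation}

\emph{The law of $G$.} Let $j(G)$ be the value at $t=0$ of the Jacobi field with
value $1$ and slope $0$ at $t=T$. On $\cC$ we have $j\ge0$, and $j>0$ exactly
when $q$ is positive definite on $\{y(0)=0\}$. Let $\E_0$ refer to the Gaussian
field $G(y,t)=W(y,t)-W(0,t)-yW_x(0,t)$. Then for $\Theta\ge0$ we have the formula
of Kac--Rice type
\begin{equation}\label{palm}
\E\,\Theta(G)=\E_0[\Theta\,j\,1_\cC].
\end{equation}
To prove it, label the characteristics by $x_0=\gamma(T)$. In physical time each
is adapted to the noise, and following it rotates every pair
$(d\beta_m,d\beta'_m)$ by an adapted angle. By L\'evy's theorem, its field $G$
has the Gaussian law above. Moreover $\partial\gamma(0)/\partial x_0=j$, and
almost every $x$ is reached by exactly one minimizer. Changing variables from $x$
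to $x_0$ in $\int\Theta\,dx$, and using homogeneity, gives (\ref{palm}).

In particular $j>0$ almost surely. Hence $\psi_T$ is smooth near $0$, and
\begin{equation}\label{xi}
\xi_T=\min_{y(0)=1}q(y)=q(J)=-\dot J(0),
\end{equation}
where $J=\partial\gamma/\partial x$ is the Jacobi field with $J(0)=1$ and
$\dot J(T)=0$. Since $q(|y|)=q(y)$, we have $J\ge0$.

\emph{Shifts of the force.} Let $\chi$ be the indicator of a union of windows,
and let $h_\eta=\chi(t)(\eta_2g_2+\eta_3g_3+\eta_4g_4)$. We write $G+h_\eta$ for
the field that adds $\int h_\eta(y(t),t)dt$ to $H$. Since $f_1f_2\neq0$, this is
a Cameron--Martin shift. For bounded $\eta$, the logarithm of its density is
$O(|\eta|\sum_\chi N_k)$, the sum being over the windows of $\chi$.

The quantities $q$, $j$, $J$ and $\xi_T$ depend on $\eta$ only through $\eta_2$.
If $G\in\cC$, $j(G)>0$, $\eta_2>0$ and $y(0)=0$, then
\begin{equation}\label{det}
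\frac{j(G)}{j(G+h_\eta)}\le\frac{q(y)}{q(y)+\eta_2\int\chi y^2}.
\end{equation}
Indeed, let $q_\eta=q+\eta_2\int\chi y^2$. By variation of constants,
$\partial_{\eta_2}\log j$ is the integral of $\chi$ against the diagonal of the
Green function of $q_\eta$. That diagonal equals $\sup_z z(t)^2/q_\eta(z)$, so
$\partial_{\eta_2}\log j\ge\partial_{\eta_2}\log q_\eta(y)$.

Let $\mathcal K$ be either the interval $\eta_0\le\eta_2\le2\eta_0$, or the
square obtained by adding $0\le\eta_3\le\eta_0$. The other components of $\eta$
are zero. Then $h_\eta\ge0$, so the shift maps $\cC$ into itself. Shifting in
(\ref{palm}) and integrating over $\mathcal K$, we get for $\Theta\ge0$ supported
in $\cC$
\begin{equation}\label{shift}
\E\,\Theta\le\frac1{|\mathcal K|}\,\E\Bigl[\Xi\int_{\mathcal K}
\Theta(G-h_\eta)\frac{j(G-h_\eta)}{j(G)}\,d\eta\Bigr],\qquad
\Xi=\exp\Bigl(C\eta_0\sum\nolimits_\chi N_k\Bigr).
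\end{equation}
When $\chi=\chi_k$ we take $\eta_0$ to be a small constant, so that
$\E\,\Xi^4\le C$.

\section{Nearly minimizing paths}\label{B}

Let $\Lambda\ge T$ be a large integer, and let $\Omega$ be the event
$\sup_{t\le T}\|W(\cdot,t)\|_{C^8}\le\Lambda$. Then
$\Pb(\Omega^c)\le Ce^{-c\Lambda}$. The letter $L$ stands for $C\Lambda^C$, with
$C$ changing from place to place. In this appendix all events are intersected
with $\Omega$.

For $\delta\le1$, a $\delta$-minimizer from $x$ is a path with $\gamma(0)=x$ and
$A(\gamma)\le\psi_T(x)+\delta$. It satisfies $\|\gamma\|^2\le C\Lambda^3$. On
$\{\|\gamma\|\le L\}$ the first six derivatives of $A$ are bounded by $L$. Also
$N_k\le L$ and $|\mathcal R(y)|\le L\|y\|^4$.

Two $\delta$-minimizers from the same point satisfy
\begin{equation}\label{cacc}
\|\gamma-\gamma'\|\le L\bigl(|e^{i\gamma}-e^{i\gamma'}|_{L^2}+\sqrt\delta\bigr).
\end{equation}
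To see this, put $y=\gamma'-\gamma$ and form $G$ along $\gamma$. The gradient of
$A$ at $\gamma$ is at most $L\sqrt\delta$, so
$\frac12\|y\|^2+\int G(y,dt)\le\delta+L\sqrt\delta\,\|y\|$. Now
$\int G(y,dt)=\int[G_y(y,T)-G_y(y,t)]\dot y\,dt$ and $|G_y|\le L|e^{iy}-1|$,
which gives (\ref{cacc}).

\emph{Two paths.} For $0<d\le L$,
\begin{equation}\label{two}
\Pb\bigl(H(y)\le\delta\text{ for some $y$ with }d\le\|y\|\le4d\bigr)
\le L\bigl[(\delta/d^2)^{5/2}+\delta d\bigr].
\end{equation}
We may assume $d\ge L\sqrt\delta$, since otherwise the bound is trivial. Put
$m=\delta/d^2+d^2$. For $y$ as in (\ref{two}), inequality (\ref{cacc}) gives
$\int g_2(y)\ge d^2/L$. Moreover $H(2y)\ge0$ and
\begin{equation}\label{eight}
2q(y)=8H(y)-H(2y)-8\mathcal R(y)+\mathcal R(2y).
\end{equation}
So $e=|y|/d$ satisfies $q(e)\le Lm$ and $\int e^2\ge1/L$.

Apply (\ref{shift}) on the square, with $\chi=1$ and $\eta_0=1/L$. Let $\Theta$
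indicate that $G\in\cC$, that $\max N_k\le L$, and that such a $y$ exists. Where
the integrand is nonzero, $\Xi\le C$, and the ratio of the $j$'s is at most $Lm$
by (\ref{det}). Let $\eta,\eta'$ be two such points with $\eta_2\le\eta_2'$, and
take $y,e$ belonging to $\eta$. At both points the numbers $H(\pm\sqrt m\,e)$ are
nonnegative, with sum at most $Lm^2$. Their difference changes between the two
points by $2|\eta_3-\eta'_3|\int g_3(\sqrt m\,e)$. If $m\le1/L$, the last
integral is at least $m^{3/2}/L$, and therefore $|\eta_3-\eta_3'|\le L\sqrt m$.
For larger $m$ this bound is trivial.

If $\eta_3=\eta'_3$, the condition $H(y)\ge0$ at $\eta'$ gives
$\eta_2'-\eta_2\le L\delta/d^2$. The integral in (\ref{shift}) is thus at most
$Lm^{3/2}\delta/d^2$, which proves (\ref{two}).

Using the interval in place of the square, (\ref{shift}) also gives, for any
$m>0$,
\begin{equation}\label{slack}
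\Pb(G-mg_2\notin\cC)\le Lm ,
\end{equation}
because the relevant $\eta_2$ fill an interval of length at most $m$.

\emph{Three paths.} Let $r,d\ge L\sqrt\delta$ and $d\le1$. Let $\mathcal T$ be
the event that three $\delta$-minimizers from $0$ satisfy
$\|\gamma_1-\gamma_2\|\ge r$ and $\|\gamma_3-\gamma_i\|\ge d$ for $i=1,2$. Then
\begin{equation}\label{three}
\Pb(\mathcal T)\le L\delta^2r^{-3}d^{-11}.
\end{equation}
The functions $e^{i\gamma_1},e^{i\gamma_2},e^{i\gamma_3}$ lie on a sphere of
radius $\sqrt T$ in $L^2$. By (\ref{cacc}) and the law of sines, the angle of
their triangle at $e^{i\gamma_1}$ has sine at least $d/L$. Again by
(\ref{cacc}), the unit vectors along the two adjacent sides have $H^1$ norm at
most $L$. Project them on the step functions with $n\asymp L/d$ equal steps. They
still span an area at least $d/L$. By the Cauchy--Binet formula, the projection
of the triangle on one of $O(n^2)$ fixed coordinate planes has area at least
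$S=rd^3/L$. Its inradius is then at least $S/L$.

Fix such a plane, and let $\omega(\gamma)\in\mathbb R^2$ be the projection of
$e^{i\gamma}$, so that $|\omega|\le\sqrt T$. We can write
$A=A^\perp+\zeta\cdot\omega$, where $\zeta$ is a Gaussian vector with covariance
$f_1^2\,\mathrm{Id}$, independent of $A^\perp$. Fix $A^\perp$ and let
$F(\zeta)=\min A$. Suppose that the triangle occurs at $\zeta_0$, and let
$\omega$ lie in its half-size copy about the incenter. Using the three paths as
competitors,
\[
F(\zeta)-\omega\cdot(\zeta-\zeta_0)\le F(\zeta_0)+\delta-|\zeta-\zeta_0|S/L .
\]
Thus, for a set of $\omega$ of area at least $S/4$, the function
$F-\omega\cdot\zeta$ attains its maximum, and does so only within $L\delta/S$ of
$\zeta_0$. By Fubini's theorem, the set of such $\zeta_0$ has area at most
$L\delta^2/S^3$. Summing over the planes proves (\ref{three}).

It follows that \emph{almost surely every shock has exactly two minimizers}.
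Indeed, a point with three minimizers at mutual distances greater than $d$ is
surrounded by an interval of length $\delta/L$ whose points have three such
$\delta$-minimizers. By (\ref{three}) and homogeneity this has probability
$O(\delta)$ for fixed $d$ and $\Lambda$, and $\delta$ is arbitrary.

\section{Derivation of (\ref{mix})}\label{C}

We use the following estimates from \cite{bor}, valid for any initial data and
$\nu\le1$. After one unit of time, $\max u_x$ is bounded by a polynomial in the
$C^4$ norms of the increments of $W$ during that unit. After two units,
$\E\int u_{xx}^2dx\le C\nu^{-3}$.

For the moment let $t$ be physical time, and let $\phi$ be a periodic solution of
$\phi_t+u\phi_x=\nu\phi_{xx}$. Assume that $u$ and $\phi$ at time $0$ are
independent of the later noise. We claim that the total variation satisfies
\begin{equation}\label{tv}
\E\TV\phi(t)\le Ce^{-ct}\,\E\TV\phi(0).
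\end{equation}
The proof adapts to $\nu>0$ an idea of Boritchev and Khanin \cite{bkh}, which is
to force all minimizers through an arc chosen according to the past.

By the Cole--Hopf transformation,
$\phi(x,t+1)=\int\phi(z,t)\,\Pi(x,dz)$ for a probability kernel $\Pi$. Write
$u=\psi_x$. With conditional probability at least $c$, the noise on $[t-1,t]$
ensures $|u(\cdot,t)|\le C$. Among ten equal arcs choose one, $Y$, which carries
at most a tenth of $\TV\phi(t)$, and call its center $x_0$. Let
$0\le\varphi\le1$ be a fixed smooth profile, equal to $1$ off $Y$ and to $0$ on
the middle half of $Y$.

With probability at least $c$, the increment $W(x,t+t')-W(x,t)$, $0\le t'\le1$,
is as close as we wish to $-K\cos(x-x_0)\min(1,t'/\epsilon)$. For small
$\epsilon$, the potential term of the action is then close to
$-K\cos(z-x_0)$, where $z$ is the position of the path at time $t$. This holds
uniformly on sets of bounded kinetic energy. Choose $K$ large and then $\epsilon$
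small. Then all inviscid minimizers on $[t,t+1]$, for either of the data $\psi$
and $\psi-\varphi$, start in the middle half of $Y$. The two inviscid solutions
therefore agree at time $t+1$.

By the usual vanishing viscosity estimate, applied to the equation for $\psi-W$,
the two viscous solutions differ by at most $1/2$. This says that
$\int e^{\varphi/2\nu}\,\Pi(x,dz)\le e^{1/4\nu}$. Hence $\Pi(x,Y)\ge9/10$ for all
$x$.

By the coarea formula, $\phi(t)$ is a constant plus a superposition of indicators
of arcs, of total weight $\frac12\TV\phi(t)$. The solution issued from such an
indicator crosses each level at most twice, because the number of sign changes
cannot increase \cite{ang}. Its variation is thus twice its oscillation. In
particular $\TV\phi$ never increases. On the event just described, an arc with no
endpoint in $Y$ produces an oscillation at most $1/10$. The other arcs have
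weight at most $\frac1{10}\TV\phi(t)$. So
$\TV\phi(t+1)\le\frac3{10}\TV\phi(t)$, and iteration proves (\ref{tv}).

The equation for $\phi$ is the linearization of the equation for $\psi$.
Interpolating between two initial data, we find that the solutions started at
$-T$ and $-T'$ satisfy
\begin{equation}\label{L1}
\E\|u^\nu_T-u^\nu_{T'}\|_{L^1}\le Ce^{-cT}.
\end{equation}
So they converge as $T\to\infty$, and the limit is the steady state. The bound
also passes to $\nu=0$. The inequality
$\|v_x\|_{L^1}^2\le C\|v\|_{L^1}\|v_{xx}\|_{L^1}$ and homogeneity now give
(\ref{mix}).

Return to backward time, and start $\phi$ from $e^{ix}$ at time $t$. Its real and
imaginary parts are derivatives of $\psi^\nu$ with respect to the data, in which
$\psi^\nu$ is concave. They therefore converge to the inviscid derivatives
wherever these exist. At a point $x$ with a unique minimizer $\gamma_x$, the
limit is $e^{i\gamma_x(t)}$. Taking the variation over such points, Fatou's lemma
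gives
\begin{equation}\label{hyp}
\E\TV_x e^{i\gamma_x(t)}\le Ce^{-ct},\qquad\text{and hence}\qquad
\E J(t)\le Ce^{-ct}.
\end{equation}

\section{Sums over shocks}\label{Dapp}

At a shock let $\gamma_\mp$ be the limits of the minimizers from the left and
from the right. Form $G$ along $\gamma_-$, put $y=\gamma_+-\gamma_-$, and define
\[
\mathsf M(\theta)=\frac1{2\pi}\,\E\sum_{\text{shocks}}\frac{\theta(G,y)}s .
\]
At a small distance $l$ to the left of the shock, the translate of $\gamma_+$ has
excess action $sl+o(l)$. It is therefore a $\delta$-minimizer on an interval of
length $(1+o(1))\delta/s$. As $\delta\to0$, all $\delta$-minimizers from that
interval approach $\gamma_-$ or $\gamma_+$ in $H^1$. Dividing (\ref{two}) by
$\delta$, using Fatou's lemma and summing over dyadic scales, we obtain
\begin{equation}\label{small}
\mathsf M(\|y\|\le d;\ \Omega)\le Ld .
\end{equation}

Next let $w(y)=\int\chi g_2(y)$, and let $\theta\ge0$ be lower semicontinuous and
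vanish where $w=0$. Take $\mathcal K$ to be the interval. Then
\begin{equation}\label{slice}
\theta(G-h_\eta,y)\,\frac{j(G-h_\eta)}{j(G)}\le B(G)\,w(y)
\quad\Longrightarrow\quad \mathsf M(\theta)\le\eta_0^{-1}\E[\Xi B],
\end{equation}
the hypothesis being required for all $y$ and all $\eta\in\mathcal K$ with
$G-h_\eta\in\cC$.

To prove this, fix $\epsilon>0$. For $G\in\cC$ let $\Theta_\delta(G)$ be the
infimum of $\theta(G,y)$ over the $y$ with $H(y)\le\delta$ and $w(y)\ge\epsilon$,
and zero if there is no such $y$. By the remarks above,
$\mathsf M(\theta1_{w>\epsilon})\le\liminf_{\delta\to0}\delta^{-1}\E\Theta_\delta$.
Apply (\ref{shift}). A path $y$ admissible for one value of $\eta_2$ is
admissible for all larger ones. After $\eta_2$ has increased by more than
$\delta/w(y)$, the field $G-h_\eta$ has left $\cC$. So the integral in
(\ref{shift}) is at most $B\delta$. Letting $\epsilon\to0$ proves (\ref{slice}).

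We can now prove the first bound in (\ref{D}). At a shock, $H(y)=0$ and
(\ref{ode}) applies. If $\rho_k>1$ for some $k$, then $w_k^2>c/N_k$. Otherwise
$|y|\le\rho\le1$ everywhere, and (\ref{taylor}), (\ref{ode}) and (\ref{eight})
give
\[
q(y)<C\Sigma,\qquad \Sigma=\sum_lN_l^4w_l^4 .
\]
Hence $\sum_k(\theta_k+\theta'_k)\ge1$ at every shock, where
\[
\theta_k=1\{w_k^2>c/N_k\},\qquad
\theta_k'=1\{q(y)<C\Sigma\}\,N_k^4w_k^4/\Sigma .
\]
Use (\ref{slice}) with $\chi=\chi_k$. The shift changes $N_k$ by a bounded
factor. For $\theta_k$ we may take $B=CN_k$. For $\theta_k'$, inequality
(\ref{det}) bounds the ratio of the $j$'s by $C\Sigma/w_k^2$, so we may take
$B=CN_k^4$. Each window thus contributes at most $C$, and
$D_T(0)=\mathsf M(1)\le CT$.

\section{Evaluation of the viscous tail}\label{E}

Here we prove (\ref{split}). Take $\Lambda=\lceil\log^2(1/\nu)\rceil$, so that
$L$ is a power of $\log(1/\nu)$, and work on $\Omega$. The complement of $\Omega$
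has probability smaller than any power of $\nu$. Its contribution to $I_T(\nu R)$
is equally small, because the integrand is at most $s/\nu R$ and
$\sum s\le2\pi\sup u_x$ has bounded moments. We fix the scales
\[
\delta=\nu^{0.999},\qquad d_1=\nu^{2/7},\qquad d_2=\nu^{0.002},\qquad
\sigma=\nu^{0.32},\qquad\ell=\nu^{0.677}.
\]

\emph{Reduction to a finite-dimensional integral.} Write $u^\nu=\psi^\nu_x$, and
divide $[0,T]$ into $n\le L$ steps of length $\tau=\Lambda^{-4}$. By the
Feynman--Kac formula, $Z=e^{-\psi^\nu(x)/2\nu}$ is the integral over the nodes
$z_1,\dots,z_n$ of a product of one-step kernels
\[
\mathsf K(x,z)=(4\pi\nu\tau)^{-1/2}e^{-(x-z)^2/4\nu\tau}\,
\E_b\exp\Bigl(-\frac1{2\nu}\int W(\gamma_0+\sqrt{2\nu}\,b,dt)\Bigr).
\]
Here $\gamma_0$ is the segment from $x$ to $z$, and $b$ is a Brownian bridge. The
integral is defined by parts, using It\^o's formula in $b$.

Let $|x-z|\le1$. After time is rescaled to $[0,1]$, $\tau$ times the action is a
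perturbation of size $\tau\Lambda$ of the free action. So there is a unique
minimizer from $x$ to $z$. It depends smoothly on $(x,z)$, and its action is
$a(x,z)=(x-z)^2/2\tau+O(\Lambda)$ in $C^4$. As usual in semiclassical analysis,
we shift the bridge to this minimizer. The result is
\begin{equation}\label{wkb}
\mathsf K=(4\pi\nu\tau)^{-1/2}e^{-\tilde a/2\nu},\qquad
\tilde a=a-2\nu\log\E_b\exp\Bigl(\int\Gamma_v(b,t)\,db+\tfrac12\int\Gamma_{vv}(b,t)\,dt\Bigr),
\end{equation}
where $\Gamma(v,t)=G(\sqrt{2\nu}\,v,t)/2\nu$ and $G$ is formed along the
minimizer. We have $|\Gamma_v|\le C\Lambda|v|$ and $|\Gamma_{vv}|\le C\Lambda$,
and the same bounds hold for two derivatives in $(x,z)$. By Brownian scaling, the
exponent in (\ref{wkb}) and these derivatives have bounded exponential moments of
order $c/\tau\Lambda$. Hence $\|\tilde a-a\|_{C^2}\le C\nu$.

For arbitrary $x,z$ we use only $|W_x|,|W_{xx}|\le\Lambda$. Apart from boundary
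factors, which telescope, this gives
$\mathsf K\le C(\nu\tau)^{-1/2}\exp(-(x-z)^2/8\nu\tau+C\Lambda^2\tau/\nu)$. Each
derivative in $x$ costs a factor $L(1+|x-z|)/\nu$. So node vectors with a step
longer than $1$ contribute at most $e^{-c\Lambda^4/\nu}$ to $Z$ and to its first
two derivatives.

To any other node vector we assign the action of the piecewise minimizing path
through it. By (\ref{wkb}), those with action at least $A_0$ contribute at most
$e^Le^{-A_0/2\nu}$. A $\delta$-minimizer $\gamma$ has steps at most $1/4$, and a
cube of side $\nu$ around its nodes contributes at least
$e^{-L}e^{-A(\gamma)/2\nu}$. Since $|\psi_T|\le C\Lambda^3$, long steps and nodes
with excess action above $\delta/3$ are negligible, meaning that their relative
weight is $O(\nu^{10})$. With averages taken in the normalized integral,
\begin{equation}\label{var}
\xi^\nu_T=\langle\tilde a_{xx}(x,z_1)\rangle-
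\frac1{2\nu}\operatorname{Var}\tilde a_x(x,z_1)+O(\nu).
\end{equation}

\emph{Classification of points.} Let $\gamma_1$ be a minimizer from $x$. Call $x$
\emph{simple} if all its $\delta$-minimizers lie within $d_1$ of $\gamma_1$. A
\emph{pair} consists of $\gamma_1$ and a $\delta$-minimizer $\gamma_2$ with
$\|\gamma_1-\gamma_2\|>d_2$. The pair is \emph{isolated} if every path $\gamma$
from $x$ satisfies
\begin{equation}\label{iso}
A(\gamma)-\psi_T(x)\ge\ell r\qquad\text{whenever}\quad
r=\min_i\|\gamma-\gamma_i\|>\sigma .
\end{equation}
Summing (\ref{two}) over dyadic scales, $x$ fails to be simple with probability
at most $L\delta$. A $\delta$-minimizer at a distance between $d_1$ and $d_2$
from $\gamma_1$ exists with probability at most $L\nu^{1.001}$. Applying
(\ref{three}) with tolerance $C\ell r$ at each dyadic $r$,
\begin{equation}\label{notiso}
\Pb(\text{some pair is not isolated})\le L\ell^2\sigma^{-1}d_2^{-11}=L\nu^{1.012},
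\end{equation}
and the same bound holds with $2\ell$ in (\ref{iso}). So, except with probability
$L\nu^{1.001}$, a point is simple or has an isolated pair.

Call a shock \emph{good} if its two minimizers form an isolated pair. Then
\begin{equation}\label{bad}
\mathsf M(\text{not good};\ \Omega)\le L\nu^{0.002}.
\end{equation}
For $\|y\|\le d_2$ this is (\ref{small}). For the other shocks use (\ref{slice})
with $\chi=1$ and $\eta_0=\nu$. Let $\theta$ be the indicator of the open set
where $\max N_k<L$, $\|y\|>d_2$, $H(y)<\nu$ and (\ref{iso}) fails. There
$w(y)\ge d_2^2/L$. The shift raises $H$ by at most $4\nu T$, so the shifted field
has a pair violating (\ref{iso}) with $2\ell$. We may take $B$ to be $Ld_2^{-2}$
times the indicator of this event. By (\ref{notiso}),
$\mathsf M(\theta)\le L\nu^{0.008}$.

\emph{Simple points.} Let $\mathcal H(\mathbf y)\ge0$ be the excess action when
the nodes of $\gamma_1$ are displaced by $\mathbf y\in\mathbb R^n$, and let
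$\mathsf q$ be its Hessian at $0$. At a simple point, $\mathcal H\le\delta$
implies $|\mathbf y|\le r_1=Ld_1$. Let $|\mathbf y|\le2r_1$ and
$\lambda=\nu^{-1/14}$. The two inequalities $\mathcal H(\pm\lambda\mathbf y)\ge0$
bound the cubic term of $\mathcal H(\mathbf y)$ by
$\mathsf q(\mathbf y)/2\lambda+L\lambda|\mathbf y|^4$. Hence
\[
|\mathcal H-\tfrac12\mathsf q|\le\nu^{1/14}(\mathsf q+L\nu)
\qquad\text{for }|\mathbf y|\le2r_1 .
\]
The ellipsoid $\{\mathsf q<\delta\}$ therefore lies in this ball, and
$\mathcal H\ge\delta/3$ outside the ellipsoid. Inside it, the normalized
integrand is $1+O(\nu^{1/15})$ times the Gaussian density with covariance
$2\nu\mathsf q^{-1}$. Outside it, both have negligible mass. On the ellipsoid the
second derivatives of $\tilde a$ differ by $O(Lr_1)$ from those of $a$ at the
center, and $|a_{xz}|\ge1$. Since
$\xi_T=a_{xx}-a_{xz}^2(\mathsf q^{-1})_{11}$, formula (\ref{var}) gives
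\begin{equation}\label{simple}
|\xi^\nu_T-\xi_T|\le L\nu^{1/15}(1+|\xi_T|).
\end{equation}

For $R\le\nu^{-0.38}$ this already proves (\ref{split}), because $L\delta$ and
$\nu I_T\le L\nu$ are much smaller than $\nu^cR^{-5/2}$. From now on let
$R\ge\nu^{-0.38}$.

At a point with an isolated pair, apply (\ref{iso}) to $\gamma_1\pm y$ with
$\|y\|=2\sigma$. This gives $q(y)\ge\nu\|y\|^2/4\sigma^2$. By (\ref{xi}),
$\xi_T\ge-L\sigma^2/\nu>-R$, so such points do not contribute to $p_T(R)$. It
remains to show that
\begin{equation}\label{goal}
\Pb(\xi^\nu_T<-R,\ \text{not simple})=\nu I_T(\nu R)+O(\nu^{1+c}).
\end{equation}

\emph{Shock layers.} Let $x$ have an isolated pair, and let
$X=\{x':|x'-x|\le\nu^{0.678}\}$. Translating paths by $x'-x$ changes
$A(\gamma)-A(\gamma_i)$ by at most $L|x'-x|\,\|\gamma-\gamma_i\|$. By
(\ref{iso}), every $\delta$-minimizer from $x'\in X$ is then within $\sigma$ of a
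translate of $\gamma_1$ or $\gamma_2$. Its first node lies in one of the
intervals $U_i=\{|z-\gamma_i(\tau)|\le2\sigma\}$. On $X\times U_i$, both $a_x$
and $\tilde a_x$ equal $u_i+O(L\sigma)$, where $u_i=a_x(x,\gamma_i(\tau))$. Put
$s=|u_1-u_2|$.

If $s\le\nu^{0.315}$, then (\ref{var}) gives $\xi^\nu_T>-R$ on $X$, and $X$
contains no shock of amplitude as large as $\sqrt{\nu R}$.

If $s>\nu^{0.315}$, the $U_i$ are disjoint. Define $\psi_i$ and $\psi_i^\nu$ by
restricting the minimum and the integral to $z_1\in U_i$. Their slopes on $X$ are
$u_i+O(L\sigma)$. Their values at $x$ lie between $\psi_T(x)-L\nu$ and
$A(\gamma_i)+L\nu$. So $\psi_1-\psi_2$ and $\psi^\nu_1-\psi^\nu_2$ are monotone,
with slopes of modulus $s(1+O(\nu^c))$, and vanish within $C\delta/s\ll|X|$ of
$x$. In particular $\psi_T=\min(\psi_1,\psi_2)$ has in $X$ exactly one shock of
amplitude larger than $L\sigma$. That amplitude is $s(1+O(\nu^c))$.

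As in (\ref{var}), $|\partial_x^2\psi^\nu_i|\le L\sigma^2/\nu$. Also
$Z=e^{-\psi_1^\nu/2\nu}+e^{-\psi_2^\nu/2\nu}$, up to a negligible term. Therefore,
on $X$,
\[
\xi^\nu_T=-\bigl(1+O(\nu^c)\bigr)\frac{s^2}{8\nu}
\operatorname{sech}^2\frac{\psi^\nu_1-\psi_2^\nu}{4\nu}+O(\nu^cR),
\]
and consequently
\begin{equation}\label{layer}
\bigl|\{x'\in X:\xi^\nu_T<-R\}\bigr|=
\frac{8\nu}s\Bigl[\ach\Bigl(\frac s{\sqrt{8\nu R}}\Bigr)+O(\nu^c)\Bigr].
\end{equation}
Here $s$ may be replaced by the amplitude of the shock.

All points $x$ attached in this way to one shock lie in the interval $X$ of any
one of them. Summing (\ref{layer}) over shocks, and using $D_T(0)\le CT$ for the
error, gives the upper bound in (\ref{goal}).

For the lower bound, let $x$ be a good shock of amplitude at least
$\sqrt{8\nu R}$. Now $A(\gamma_1)=A(\gamma_2)$, so the set in (\ref{layer}) lies
within $L\nu/s$ of $x$. These sets are disjoint for different shocks. On them
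$|\psi_1-\psi_2|\le L\nu<\delta$, so there is a $\delta$-minimizer near each
$\gamma_i$ and the points are not simple. By (\ref{bad}), the shocks that are not
good contribute $O(\nu^c)$ to $I_T(\nu R)$. This proves (\ref{goal}), and hence
(\ref{split}).

\section{Abundance of weak shocks}\label{F}

Here we prove the second bound in (\ref{D}). We keep $T$ fixed and use
$\nu\to0$ as an auxiliary parameter. For $1\le k<T$, consider the following
conditions on $G$:
\begin{itemize}
\item[(i)] $N_k\le K$ and $\sum_{l<k}N_l\le Kk$;
\item[(ii)] every $y$ that minimizes the part of $H$ on $[k+1,T]$, given
$y(k+1)$, has $w_l(y)\le c_1/2$ for all $l\ge k+n_0$.
\end{itemize}
For a large constant $K$, (i) has probability at least $3/4$. The constant
$c_1=c_1(K)$ is chosen below. In (ii), the restrictions of $\gamma$ and
$\gamma+y$ to $[k+2,T]$ are the unique minimizers from their starting points. So
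by (\ref{hyp}), (ii) has probability at least $3/4$ for a large constant $n_0$.

Let $G\in\cC$ satisfy (i) and (ii), and put
$G_\lambda=G+\chi_k(g_2-\lambda g_4)$. Then $G_\lambda\in\cC$ exactly when
$\lambda\le\lambda_*$, where $1/2\le\lambda_*\le C$. The lower bound holds
because $g_4\le2g_2$. The upper bound follows by testing with a fixed bump
supported in window $k$.

Let $y$ minimize $H$ for $\lambda=\lambda_*+\nu/8$. The minimum is negative, so
$\sup_kg_2(y)\ge1/(\lambda_*+1)$. By (\ref{ode}), Gronwall's inequality and (ii),
\begin{equation}\label{drop}
w_k(y)\ge c_1,\qquad|\dot y(0)|\ge e^{-Ck},\qquad
w_l(y)\le c_1/2\quad\text{for } l\ge k+n_0 ,
\end{equation}
the first inequality defining $c_1$. For
$\lambda_*-\nu/8\le\lambda\le\lambda_*$ we have $G_\lambda\in\cC$ and
$H(y)\le\nu$.

Let $\mathcal F_k$ be the event that some $y$ with $H(y)\le\nu$ solves
$d\dot y=G_y(y,dt)$ on $[0,1]$ and satisfies (\ref{drop}). Shift in (\ref{palm})
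from $G$ to $G_\lambda$, and integrate over $0\le\lambda\le C$. The
Cameron--Martin density is bounded below by (i), and $j(G_\lambda)\ge j(G)$.
Hence $\Pb(\mathcal F_k)\ge c\nu$, with $c$ independent of $k$ and $T$.

By (\ref{notiso}), outside an event of probability $o(\nu)$ every such $y$ gives
an isolated pair, with $s=|\dot y(0)|$. Any two such $y$ are then within $\sigma$
of each other. By (\ref{drop}), at most $n_0$ of the events $\mathcal F_k$ occur
together. Moreover $|\psi_1-\psi_2|\le\nu$ at $x=0$. By Appendix~\ref{E}, this
point lies within $2\nu/s$ of a shock whose amplitude is between $s/2$ and $2s$.
For $m<T$ we conclude that
\[
cm\nu\le\sum_{k=1}^m\Pb(\mathcal F_k)\le
8n_0\,\nu\,D_T\bigl(\tfrac12e^{-Cm}\bigr)+o(\nu).
\]
Dividing by $\nu$ and letting $\nu\to0$ completes the proof of (\ref{D}).

\section{Derivation of (\ref{inv})}\label{G}

\emph{Upper bound.} By dyadic summation and the exponential moments of $N_0$, it
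is enough to treat the event $-2R\le\xi_T<-R$, $N_0\le\sqrt R$, with $R$ large.
On it, (\ref{jac}) and (\ref{xi}) give $v_0\ge cRN_0^{-3/2}$. Let $k$ maximize
$(1+k)N_kv_k$, and let $V$ be the power of two with $V\le v_k<2V$. Write $M$ for
quantities of the form $C[(1+k)N_0N_k]^C$. Then
\[
V\ge R/M,\qquad\sum_lN_l^4v_l^4\le MV^4 .
\]
Put $e=\min(1,Rt)\,J$. By Gronwall's inequality $J\le C$ on $[0,1/R]$.
Integrating by parts, and using (\ref{taylor}) and (\ref{jac}), we get
\[
q(e)=R^2\int_0^{1/R}J^2\le CR,\qquad\int_ke^2\ge V^2/2,\qquad
|\mathcal R(\lambda e)|\le M\lambda^4V^4 .
\]
For fixed $k$ and $V$, apply (\ref{shift}) on the square with $\chi=\chi_k$. We
bound three factors.

The ratio of the $j$'s is at most $CR/V^2$, by (\ref{det}).

The values of $\eta_3$ are confined to an interval of length $M\sqrt R/V$. To see
this, argue as for (\ref{two}) with the paths $\pm\lambda e$, where
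$\lambda=\sqrt R/V^2$. The sum of the two values of $H$ is at most $MR^2/V^4$. If
$\lambda\sup_ke\le1$, then $\int_kg_3(\lambda e)\ge cR^{3/2}/V^3$, which gives
the claim. Otherwise $M\sqrt R/V\ge1$ and there is nothing to prove.

The values of $\eta_2$ are confined to a set of measure at most
$M\min(1,v_k(G))/V$. Indeed, $\xi_T(G-h_\eta)$ decreases in $\eta_2$ at the rate
$v_k^2$, which is at least $V^2$ on that set. So the measure is at most
$R/V^2\le M/V$. On the set we also have, by Green's identity,
\[
\xi_T(G)-\xi_T(G-h_\eta)=\eta_2\int_kJ_G\,J_{G-h_\eta}\le2V\,v_k(G).
\]
So the measure is also at most $2v_k(G)/V$.

Multiplying the three factors and summing over $V\ge R/M$ and over $k$, the
probability is at most
\[
R^{-5/2}\sum_k\E\bigl[\Xi M\min(1,v_k)\bigr].
\]
By (\ref{jac}), $v_k\le CN_k\int_kJ$. H\"older's inequality and (\ref{hyp}) then
bound the $k$th term by $C(1+k)^Ce^{-ck}$. This proves the upper bound.

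\emph{An expansion uniform in $T$.} Let
$\Psi(x)=\psi_T(x)-\psi_T(0)-x\psi_T'(0)$. We claim that there is a constant $K$
such that, for every large $T$ and with probability at least $1/2$, $\Psi$ is
$K$-Lipschitz and
\begin{equation}\label{peano}
|\Psi(x)-b_2x^2-b_3x^3|\le Kx^4\quad\text{for }|x|\le1,\qquad|b_2|,|b_3|\le K .
\end{equation}
The Lipschitz bound follows from the bound on $\max u_x$. For the expansion, use
(\ref{slack}) and (\ref{cacc}) with $T=\Lambda=n$, together with (\ref{L1}). By
the Borel--Cantelli lemma, almost surely for all large $n$,
\[
\|y\|^2\le n^CH(y)\quad\text{whenever }H(y)\le1,\qquad
\operatorname{osc}(\psi_{n+1}-\psi_n)\le e^{-cn}.
\]
By the first bound, minimizers from $|x|\le n^{-C}$ stay in a ball on which the
Hessian of $A$ is at least $n^{-C}$. The implicit function theorem then bounds
five derivatives of $\psi_n$ on that interval by $n^C$.

Let $P_n$ be the Taylor polynomial of degree four of $\psi_n-\psi_n(0)$. On
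$|x|\le e^{-cn/5}$ we have $|P_{n+1}-P_n|\le n^Ce^{-cn}$, so the coefficients of
$P_n$ converge exponentially. For small $x$, take
$n=\min(T,\lceil C\log(1/|x|)\rceil)$. Then
$\psi_T(x)-\psi_T(0)=P_n(x)+O(x^4)=P_T(x)+O(x^4)$. The implied constant is almost
surely finite and independent of large $T$, which proves (\ref{peano}).

\emph{Lower bound.} Use (\ref{palm}) with horizon $T+1$. Under $\E_0$, the parts
of $G$ on $[0,1]$ and on $[1,T+1]$ are independent. Restrict the second part to
the set $\cC$ for horizon $T$. Then $j$ is the product of the $j$ of that part
and of the value $\tilde j$ at $t=0$ of the same Jacobi field normalized at
$t=1$. The first factor turns the law of the second part into the law seen from a
minimizer. Minimizing over the path on $[1,T+1]$ leaves
\[
\tilde H(y)=\int_0^1\bigl[\tfrac12\dot y^2dt+G(y,dt)\bigr]+\Psi(y(1)).
\]
It is therefore enough to show, for each $\Psi$ as in (\ref{peano}), that
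\begin{equation}\label{last}
\E_0\bigl[\tilde j;\ \tilde H\ge0,\ -\tfrac74R\le\xi_{T+1}<-\tfrac54R\bigr]\ge cR^{-5/2}.
\end{equation}

Restrict $G$ on $[0,1]$ to a fixed compact set of positive probability, and
consider $G+h_\eta$ with $\chi=\chi_0$. By compactness, all constants below are
uniform in $G$, $b_2$ and $b_3$. Choose $\eta_2^*$ so that the lowest eigenvalue
of the quadratic part of $\tilde H$ is zero. By Sturm--Liouville theory this
eigenvalue is simple. Its normalized eigenfunction $e$ is positive, with
$\dot e(0)>0$. Since $\int e^3>0$, we can choose $\eta_3^*$ so that the cubic
part of $\tilde H$ vanishes at $e$.

Then $\tilde H\ge0$ for a large constant $\eta_4^*$. Indeed, suppose
$\tilde H(y)<0$. Then $\|y\|\le C$ and $\int g_4(y)\le C/\eta_4^*$, so $\sup|y|$
is small. Since $\|y\|^2\le C\sup|y|$, the norm $\|y\|$ is small too. Write
$y=\lambda e+z$ with $z$ orthogonal to $e$ in $L^2$. By (\ref{taylor}) and
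(\ref{peano}),
\[
0>\tilde H(y)\ge c\|z\|^2-C\lambda^4+\eta_4^*\int g_4(y).
\]
This forces $\|z\|\le C\lambda^2$, and then $\int g_4(y)\ge c\lambda^4$. For
large $\eta_4^*$ we have a contradiction.

Now take $\eta=\eta^*+(m,m',m'')$ with
\[
0.6\le mR/\dot e(0)^2\le0.7,\qquad|m'|\le\sqrt m,\qquad1\le m''\le2 .
\]
Since $g_2\ge\frac12\sin^2y$, we have $mg_2+m'g_3+m''g_4\ge0$, so $\tilde H$
remains nonnegative. The factor $\tilde j$ has a simple zero at $m=0$, so
$\tilde j\ge c/R$. Separating the component along $e$ in (\ref{xi}) gives
$\xi_{T+1}=-\dot e(0)^2/m+O(1)$, which lies in the required interval. These
values of $\eta$ fill a volume at least $cR^{-3/2}$ inside a fixed box, on which
the Cameron--Martin density is bounded below. Shifting by $h_\eta$ and
integrating over the box gives (\ref{last}). This completes the proof of
(\ref{inv}).

\begin{thebibliography}{99}

\bibitem{note} W. E and E. Vanden Eijnden, ``Another note on forced Burgers
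turbulence,'' chao-dyn/9901029.

\bibitem{kra} R. H. Kraichnan, ``Note on forced Burgers turbulence,''
chao-dyn/9901023.

\bibitem{ekms97} W. E, K. Khanin, A. Mazel, and Ya. Sinai, ``Probability
distribution functions for the random forced Burgers equation,'' Phys. Rev.
Lett. {\bf 78}, 1904 (1997).

\bibitem{eve} W. E and E. Vanden Eijnden, ``Asymptotic theory for the probability
density functions in Burgers turbulence,'' chao-dyn/9901006; ``Statistical theory
for the stochastic Burgers equation in the inviscid limit,'' Comm. Pure Appl.
Math. {\bf 53}, 852 (2000).

\bibitem{bec} J. Bec, ``Universality of velocity gradients in forced Burgers
turbulence,'' Phys. Rev. Lett. {\bf 87}, 104501 (2001).

\bibitem{bk} J. Bec and K. Khanin, ``Burgers turbulence,'' Phys. Rep. {\bf 447},
1 (2007).

\bibitem{gk} T. Gotoh and R. H. Kraichnan, ``Steady-state Burgers turbulence with
large-scale forcing,'' Phys. Fluids {\bf 10}, 2859 (1998).

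\bibitem{bfk} J. Bec, U. Frisch, and K. Khanin, ``Kicked Burgers turbulence,''
J. Fluid Mech. {\bf 416}, 239 (2000).

\bibitem{bor} A. Boritchev, ``Sharp estimates for turbulence in white-forced
generalised Burgers equation,'' Geom. Funct. Anal. {\bf 23}, 1730 (2013);
arXiv:1201.5567.

\bibitem{hf} T. Hwa and D. S. Fisher, ``Anomalous fluctuations of directed
polymers in random media,'' Phys. Rev. B {\bf 49}, 3136 (1994).

\bibitem{ld} P. Le Doussal, ``Finite temperature functional RG, droplets and
decaying Burgers turbulence,'' cond-mat/0605490.

\bibitem{ekms00} W. E, K. Khanin, A. Mazel, and Ya. Sinai, ``Invariant measures
for Burgers equation with stochastic forcing,'' Ann. Math. {\bf 151}, 877 (2000).

\bibitem{bkh} A. Boritchev and K. Khanin, ``On hyperbolicity of minimizers for 1D
random Lagrangian systems,'' Nonlinearity {\bf 26}, 65 (2013); arXiv:1203.4990.

\bibitem{ang} S. Angenent, ``The zero set of a solution of a parabolic
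equation,'' J. Reine Angew. Math. {\bf 390}, 79 (1988).

\end{thebibliography}
\end{document}
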